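\documentclass{amsproc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}

\title[Simple Lebesgue spectrum for amenable groups]{Every countably infinite amenable
group has an action with simple Lebesgue spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every countably infinite amenable group has a free probability preserving
action whose unitary group, on the functions of mean zero, is the regular representation.
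If the non-trivial conjugacy classes are infinite, every positive real multiplicity occurs.
For the integers the generating function can be chosen with values $\pm1$.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to solve Banach's problem of simple Lebesgue spectrum for all
countably infinite amenable groups. Guenais \cite{Gu} and Downarowicz and Lacroix \cite{DL}
reduced the existence of a Lebesgue \emph{component} of multiplicity one to questions about
flat polynomials, and Guenais obtained such a component for an abelian torsion group.
El Abdalaoui and Nadkarni \cite{AN} obtained one for a non-singular transformation. In 2026
OpenAI constructed the required flat polynomials \cite{O2} and, by a separate argument, a
volume preserving diffeomorphism of $\T^3$ with simple Lebesgue spectrum \cite{O1}. Both
constructions rest on the method of stationary phase, which has no counterpart on a general
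amenable group.

Throughout, $G$ is a countably infinite amenable group and $\lambda$ is its regular
representation. The Koopman representation of a probability preserving action on $(X,\mu)$
is $sf=f\circ s^{-1}$, taken on the space $L^2_0(X,\mu)$ of real functions of mean zero.

\begin{theorem}\label{A}
Let $\pi$ be an orthogonal representation of $G$ which is contained in
$\lambda^{\oplus\infty}$, and suppose that $\lambda$ is contained in $\pi^{\oplus k}$ for
some finite $k$. Then $\pi$ is equivalent to the Koopman representation of a free mixing
probability preserving action of $G$.

In particular, for some such action and some real function $f$, the functions $1$ and
$sf$, $s\in G$, form an orthonormal basis of $L^2(X,\mu)$.
\end{theorem}

Taking $\pi=\lambda^{\oplus n}$ gives Lebesgue spectrum of any finite multiplicity. When the
group von Neumann algebra is a factor, multiplicity is measured by the von Neumann
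dimension, and it need not be an integer.

\begin{corollary}
If every non-trivial conjugacy class of $G$ is infinite, then every non-zero
subrepresentation of $\lambda^{\oplus\infty}$ is the Koopman representation of a free mixing
action. Thus Lebesgue spectrum occurs with every multiplicity in $(0,\infty]$.
\end{corollary}

The generating function in \cite{O1} is only asserted to be square integrable. Our second
theorem shows that it can be a fair coin.

\begin{theorem}\label{B}
There is a stationary sequence $(x_n)_{n\in\Z}$ of pairwise independent random signs of mean
zero such that $1$ and the $x_n$ form an orthonormal basis of the $L^2$ space of the
sequence. The laws with this property form a dense $G_\delta$ among the laws of stationary
pairwise independent sequences of signs of mean zero.
\end{theorem}

As in \cite{O1}, we make the span of one orbit absorb one function after another, restoring
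the covariance each time by a small correction in $L^2$. The mechanism of absorption is
different. In Section~\ref{sep} we show that any two orthogonal finite dimensional spaces
of random variables have almost disjoint spectra for a suitable action of a finite abelian
group. Random cocycles with values in that group then multiply the spectral density of one
space by an almost singular Riesz product, and leave that of the other almost unchanged
(Sections~\ref{riesz} and \ref{pert}). A function with almost singular spectrum is easily
absorbed (Section~\ref{main}). Theorem~\ref{B} is proved in Section~\ref{signs}. No result
of \cite{O1,O2} is used.

\section{Finite group actions which separate two orthogonal spaces}\label{sep}

Let $\Omega$ be a standard probability space. A \emph{model} is a measure preserving action
of a group $V=(\Z/3\Z)^l$, $l\ge1$, on a probability space $\Omega'$, together with a
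measure preserving map $\Omega'\to\Omega$. Through this map we regard functions on $\Omega$
as functions on $\Omega'$. We write the dual group $\widehat V$ additively and put
\[
P_\zeta\phi(\omega)=\frac1{|V|}\sum_{v\in V}\overline{\zeta(v)}\,\phi(v\omega),\qquad
P_E=\sum_{\zeta\in E}P_\zeta\quad(E\subset\widehat V).
\]
Thus $P_\zeta\phi(v\omega)=\zeta(v)P_\zeta\phi(\omega)$. A set $E$ is symmetric if $E=-E$.

\begin{lemma}\label{separation}
Let $\cS_1,\cS_2$ be orthogonal finite dimensional subspaces of $L^2_0(\Omega)$ and let
$\delta>0$. There are a model and a partition of $\widehat V\setminus\{0\}$ into symmetric
sets $E_1,E_2$ such that
\[
\|\phi-P_{E_i}\phi\|\le\delta\|\phi\|\qquad(\phi\in\cS_i,\ i=1,2).
\]
\end{lemma}

\begin{proof}
Let $\phi:\Omega\to\R^d$ now denote the column formed by orthonormal bases of $\cS_1$ and
$\cS_2$, and let $\Pi_1,\Pi_2$ be the corresponding coordinate projections of $\C^d$. For
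an orthogonal projection $P$ of $L^2(\Omega')$ put
$[P]=\E(P\phi)(P\phi)^*=\E(P\phi)\phi^*$. It is enough to make $[P_{E_i}]$ arbitrarily close
to $\Pi_i$.

A \emph{colouring} of a model is a partition of $\widehat V\setminus\{0\}$ into symmetric
sets $E_1(\omega),\dots,E_r(\omega)$ which depends measurably on $\omega$ and is constant on
orbits. It defines orthogonal projections $Q_i\psi(\omega)=P_{E_i(\omega)}\psi(\omega)$.
Together with $Q_0=P_0$ they add up to the identity. A family $(C_1,\dots,C_r)$ of positive
definite matrices with sum $I$ is \emph{attainable} if $[Q_i]\to C_i$, $1\le i\le r$, along
some sequence of coloured models. The family $(I)$ is attainable, because $[P_0]=I/|V|$ for
the shift on $\Omega^V$. This proves the lemma if one of the $\cS_i$ is zero, so assume that
neither is.

\smallskip
\emph{Step 1.} Let $(C_i)$ be attainable and $\eta>0$. We claim that there are a model in
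which $[P_\zeta]$ is invertible for all $\zeta\ne0$, a colouring $(E_i)$ independent of
$\omega$, and numbers $w(\zeta)>0$, such that
\begin{equation}\label{erase}
\sum_{i=1}^r\Big(\Big|1-\sum_{\zeta\in E_i}w(\zeta)\Big|
+\sum_{\zeta\in E_i}\big\|[P_\zeta]-w(\zeta)C_i\big\|\Big)<\eta .
\end{equation}
Start from a coloured model with each $[Q_i]$ very close to $C_i$. Put $\epsilon_0=1$ and
choose distinct $\epsilon_1,\dots,\epsilon_r\in(0,1/|V|)$. The probability
\[
\nu_\omega(v)=\frac1{|V|}\Big(1+\sum_{i=1}^r\epsilon_i\sum_{\zeta\in E_i(\omega)}\zeta(v)\Big)
\]
on $V$ has Fourier transform $\epsilon_i$ on $E_i(\omega)$. Given $\omega$, draw
$v_1,\dots,v_L$ independently with law $\nu_\omega$. Let $x\in V'=(\Z/3\Z)^L$ act on
$(\omega,v_1,\dots,v_L)$ by replacing $\omega$ with $(\sum_j x_jv_j)\omega$. This preserves
the measure, since $\nu_\omega$ is constant on orbits. If $|x|$ is the number of non-zero
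coordinates of $x$, then
\[
\E(\phi\circ x)\phi^*=\sum_{i=0}^r\epsilon_i^{|x|}[Q_i].
\]
By Fourier inversion, in the new model $[P_\zeta]=\sum_{i=1}^rw_i(\zeta)[Q_i]$ for
$\zeta\neq0$. Here $w_i$ is the product probability on $\widehat{V'}$ under which each
coordinate has the law $\frac13(1+2\epsilon_i,1-\epsilon_i,1-\epsilon_i)$. Put $\zeta\ne0$ in
$E_i$ if $i$ is the first index for which $(1+2\epsilon_i)/3$ is nearest to the proportion
of zero coordinates of $\zeta$, and let $w=w_i$ on $E_i$. By the law of large numbers
$w_i(E_i)\to1$ as $L\to\infty$. This gives \eqref{erase}.

\smallskip
\emph{Step 2.} Let $z$ be a standard complex Gaussian vector in $\C^d$ and let
$A=\{c\in\C^d:|\Pi_1c|>|\Pi_2c|\}$. By unitary invariance in each of the two blocks,
\[
B:=\E\,zz^*1_A(z)=a_1\Pi_1+a_2\Pi_2 .
\]
The conditional probability of $z\in A$ given $|\Pi_1z|$ is strictly increasing, and given
$|\Pi_2z|$ it is strictly decreasing. Hence $0<a_2<\mathbb P(z\in A)<a_1<1$. We claim that
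if $(C_i)$ is attainable and each $C_i$ is a linear combination of $\Pi_1,\Pi_2$, then the
family of the $2r$ matrices $C_iB$, $C_i(I-B)$ is attainable.

For $C\ge0$ put $\Gamma_i(C)=\E\,cc^*1_A(C_i^{-1/2}c)$, where $c=C^{1/2}z$. This function is
homogeneous of degree one and continuous at $C_i$. Also $0\le\Gamma_i(C)\le C$ and
$\Gamma_i(C_i)=C_iB$. So for each $\epsilon>0$ there is $K_\epsilon$ such that
\begin{equation}\label{hom}
\|\Gamma_i(C)-wC_iB\|\le\epsilon w+K_\epsilon\|C-wC_i\|\qquad(C\ge0,\ w>0).
\end{equation}
Take a model $(V,\Omega')$ satisfying \eqref{erase} and a large group $Y=(\Z/3\Z)^L$. Let
$V\times Y$ act on $(\Omega')^Y$, with $V$ acting diagonally and $Y$ by the shift, and map
this space to $\Omega$ through the coordinate $0$. Then
\[
P_{(\zeta,\chi)}\phi=|Y|^{-1/2}c_{\zeta,\chi},\qquad
c_{\zeta,\chi}=|Y|^{-1/2}\sum_{y\in Y}\overline{\chi(y)}\,P_\zeta\phi(\omega_y).
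\]
For $\zeta\ne0$ the law of $P_\zeta\phi$ is invariant under multiplication by cube roots of
unity. Therefore the law of $c_{\zeta,\chi}$ does not depend on $\chi$, and both
$P_\zeta\phi$ and $(P_\zeta\phi)(P_\zeta\phi)^{\mathsf T}$ have mean zero. By the central
limit theorem $c_{\zeta,\chi}$ converges in law, with its second moments, to
$[P_\zeta]^{1/2}z$ as $L\to\infty$.

For $\zeta\in E_i$ give $(\zeta,\chi)$ the colour $(i,+)$ if
$C_i^{-1/2}c_{\zeta,\chi}\in A$, and the colour $(i,-)$ otherwise. Give all the characters
$(0,\chi)$, $\chi\neq0$, one fixed colour; their contribution is at most the matrix $[P_0]$
of $(V,\Omega')$, whose norm is less than $\eta$. This is a colouring, because the group
multiplies $c_{\zeta,\chi}$ by scalars of modulus one and
$c_{-\zeta,-\chi}=\overline{c_{\zeta,\chi}}$. For large $L$ the matrices $[Q_{i,+}]$ and
$[Q_{i,-}]$ are within $2\eta$ of
\[
\sum_{\zeta\in E_i}\Gamma_i([P_\zeta])\quad\text{and}\quad
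\sum_{\zeta\in E_i}\big([P_\zeta]-\Gamma_i([P_\zeta])\big).
\]
The claim follows from \eqref{erase} and \eqref{hom}, on choosing first $\epsilon$ and then
$\eta$ small.

\smallskip
\emph{Step 3.} Apply Step 2 $n$ times to $(I)$. We obtain the attainable family
$p_1(u)\Pi_1+p_2(u)\Pi_2$, $u\in\{+,-\}^n$, where $p_i$ is the product probability giving
weight $a_i$ to $+$. Merge the colours into two, according as the proportion of $+$ in $u$
exceeds $(a_1+a_2)/2$ or not. For large $n$ this gives an attainable pair arbitrarily close
to $(\Pi_1,\Pi_2)$. Step 1 makes the colouring independent of $\omega$.
\end{proof}

\section{Riesz products in the group algebra}\label{riesz}

Let $M$ be the von Neumann algebra generated by $\lambda$ on the complex space $\ell^2(G)$.
We write $s$ for $\lambda(s)$, $\tau$ for the trace $\sum a(s)s\mapsto a(e)$, and
$\|a\|_p=\tau(|a|^p)^{1/p}$. Conjugating the coefficients defines a conjugate linear
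automorphism $a\mapsto\bar a$ of $M$, and $a$ is called \emph{real} if $\bar a=a$. We shall
use the Powers--St{\o}rmer inequality \cite{PS,Ha}, valid in any finite von Neumann algebra:
\begin{equation}\label{PS}
\|a^{1/2}-b^{1/2}\|_2^2\le\|a-b\|_1\qquad(a,b\in L^1,\ a,b\ge0).
\end{equation}

Fix $0<\theta\le\frac12$. To a finite set $S\subset G$ and a function $\alpha$ of modulus
one on $S$ we attach
\[
Z=|S|^{-1/2}\sum_{s\in S}\alpha(s)s,\qquad
\Psi(a)=\theta Z^*aZ+\frac{1-\theta}{|S|}\sum_{s\in S}s^{-1}as .
\]
The elements $\Psi(1)=1+\theta(Z^*Z-1)$ will be the factors of our Riesz products. The next
lemma, a refinement of the inner amenability of $G$ (see \cite{Ef}), makes them almost
central and uniformly far from flat.

\begin{lemma}\label{factor}
Let $h\in M$ be positive and non-zero, $F\subset G$ finite and $\eta>0$. There is a pair
$(S,\alpha)$ such that
\begin{enumerate}[\rm(i)]
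\item $s^{-1}s'\notin F$ for distinct $s,s'\in S$;
\item $\|uZu^{-1}-Z\|_2\le\eta$ for $u\in F$;
\item $\tau\big(h\Psi(1)^{1/2}\big)\le(1-\theta^2/32)\,\tau(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be the normal subgroup of elements with finite conjugacy class. Since
$G/\Delta$ is amenable, there is a finite set $\Phi\subset G$, with elements distinct modulo
$\Delta$, such that for each $u\in F$ we have $ua\in\Phi\Delta$ for all but a proportion
$\eta^2/4$ of the $a\in\Phi$. The centralizer $G_0$ of the finite set
$\Delta\cap\Phi^{-1}F\Phi$ has finite index. For $t\in G_0$ put
$O(t)=\{ata^{-1}:a\in\Phi\}$. Observe that
\begin{equation}\label{conj}
u(ata^{-1})u^{-1}=a'ta'^{-1}\quad\text{if } u\in F,\ a,a'\in\Phi,\ ua\in a'\Delta .
\end{equation}

For distinct $a,a'\in\Phi$ the centralizer of $a^{-1}a'$ has infinite index. So the set of
$t$ for which one of
\[
ata^{-1},\qquad (ata^{-1})^{-1}(a'ta'^{-1}),\qquad (ata^{-1})(a'ta'^{-1})^{-1}
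\]
lies in a given finite set is a finite union of cosets of subgroups of infinite index. By
Neumann's lemma \cite{Ne} no such union covers $G$, and hence none covers $G_0$. We can
therefore choose $t_1,t_2,\ldots\in G_0$ inductively with the following properties. The sets
$O_j=O(t_j)$ are disjoint, each has $N=|\Phi|$ elements, and their union satisfies (i).
Moreover, with $c_j=N^{-1/2}\sum_{s\in O_j}s$, the elements $c_j^*c_j-1$ have disjoint
supports, and so do the elements $c_jc_j^*-1$. Since $\|c_j\|\le\sqrt N$, it follows that
\begin{equation}\label{rowcol}
\Big\|\frac1n\sum_{j\le n}c_j^*c_j-1\Big\|_2\to0,\qquad
\Big\|\frac1n\sum_{j\le n}c_jc_j^*-1\Big\|_2\to0 .
\end{equation}

Let $S=O_1\cup\dots\cup O_n$ and let $\alpha$ be a constant $\alpha_j$ on $O_j$, so that
$Z=n^{-1/2}\sum_j\alpha_jc_j$. By \eqref{conj}, $Z$ and $uZu^{-1}$ have all but a proportion
$\eta^2/4$ of their terms in common. This gives (ii).

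Now take the $\alpha_j$ independent and uniform on the unit circle, and consider the state
$\varphi(a)=\tau(ha)/\tau(h)$. For $k\le3$, up to an error of norm $O(N^3/n)$, the element
$\E(Z^*Z)^k$ is a sum of $k!$ averages, one for each pairing of the starred with the
unstarred factors. The average belonging to a non-crossing pairing tends to $1$ in
$\|\cdot\|_2$, as we see by removing adjacent pairs successively with \eqref{rowcol}. There
is only one crossing pairing. It occurs for $k=3$ and gives
\[
n^{-3}\sum_{i,j,l}(c_lc_j^*c_i)^*(c_ic_j^*c_l).
\]
By the Cauchy--Schwarz inequality, the value of $\varphi$ on this element is bounded by the
geometric mean of its values on two non-crossing averages. Thus $\E\varphi((Z^*Z)^k)$ tends
to $1$ for $k=1$, tends to $2$ for $k=2$, and has upper limit at most $6$ for $k=3$. For
$b=Z^*Z-1$ this means
\[
\E\varphi(b)\to0,\qquad \E\varphi(b^2)\to1,\qquad\limsup\E\varphi(b^3)\le2 .
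\]
Since $\sqrt{1+x}\le1+x/2-x^2/8+x^3/16$ for $x\ge-1$, we get
\[
\limsup_{n}\E\varphi\big((1+\theta b)^{1/2}\big)\le1-\theta^2/8+\theta^3/8\le1-\theta^2/16 .
\]
So (iii) holds for some $n$ and some $\alpha$.
\end{proof}

As for the Riesz products in \cite{Bo,AN}, we measure singularity by the integral of the
square root.

\begin{lemma}\label{product}
Let $T\subset G$ be finite and $\eta>0$. There are pairs $(S_k,\alpha_k)$, $1\le k\le K$,
such that the products $s_K\cdots s_1t$ $(s_k\in S_k,\ t\in T)$ are distinct and
$m=\Psi_1\circ\dots\circ\Psi_K(1)$ satisfies
\[
m\ge0,\qquad\tau(m)=1,\qquad\tau(m^{1/2})\le\eta .
\]
\end{lemma}

\begin{proof}
Positivity is clear, and $\tau(m)=1$ follows from the distinctness of the products. Start
with $K=0$, $m=1$. It suffices to show that one more pair can be added so as to multiply
$\tau(m^{1/2})$ by at most $1-\theta^2/64$.

Apply Lemma~\ref{factor} with $h=m^{1/2}$, $F_n\uparrow G$ and $\eta_n\to0$. For large $n$
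the new products are distinct, by (i). Let $y_n$ be the resulting element $\Psi(1)$, so that
the new Riesz product is $m_n=\Psi_1\circ\dots\circ\Psi_K(y_n)$. By (ii),
$\|uy_n-y_nu\|_1\to0$ for all $u\in G$. Hence $\|m_n-my_n\|_1\to0$. By \eqref{PS} we also
have $\|uy_n^{1/2}-y_n^{1/2}u\|_2\to0$. As $\|y_n^{1/2}\|_2=1$, this extends to all $u$ in
the norm closure of $\C G$, and in particular to $a=m^{1/4}$. Consequently
$\|m_n-(ay_n^{1/2}a)^2\|_1\to0$. By \eqref{PS} again,
\[
\tau(m_n^{1/2})=\tau(ay_n^{1/2}a)+o(1)=\tau(hy_n^{1/2})+o(1),
\]
and (iii) completes the proof.
\end{proof}

\section{Random cocycles and perturbation of a stationary process}\label{pert}

Inner products are linear in the second variable, and we write
$\gamma_{\xi,\xi'}(s)=\langle\xi,s\xi'\rangle$. A representation contained in
$\lambda^{\oplus\infty}$ extends, after complexification, to $M$, and real elements of $M$
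preserve real vectors. The coefficients of such representations form the Fourier algebra
$A(G)$ \cite{Ey}. It is the predual of $M$, the pairing being
$\gamma_{\xi,\xi'}(a)=\langle\xi,a\xi'\rangle$. Finitely supported functions are dense in
$A(G)$, and multiplication by a positive definite function $\beta$ with $\beta(e)=1$ is a
contraction. So if $\beta_n$ are such functions and $\beta_n\to1$ pointwise, then
\begin{equation}\label{unit}
\gamma_n\to\gamma\ \text{in }A(G)\quad\Longrightarrow\quad
\beta_n\gamma_n\to\gamma\ \text{in }A(G).
\end{equation}
For a finite set $C\subset G$ the function $\beta_C(s)=|C\cap Cs^{-1}|/|C|$ is positive
definite.

\begin{proposition}\label{prop}
Let $G$ act on $(X,\mu)$ and let $F=(f_0,\dots,f_r,g)$ have components in $L^2_0(X,\mu)$.
Suppose that all $\gamma_{f_i,f_j}$ belong to $A(G)$ and that $g\perp sf_i$ for all $s$ and
$i$. Then there are Bernoulli shifts $X_n$ of $G$, and functions
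$F^n=(f^n_0,\dots,f^n_r,g^n)$ on them, such that
\begin{enumerate}[\rm(a)]
\item $F^n$ has the law of $F$, and for each finite $B\subset G$ the law of $(sF^n)_{s\in B}$
tends to that of $(sF)_{s\in B}$ in total variation;
\item $\gamma_{f^n_i,f^n_j}\to\gamma_{f_i,f_j}$ in $A(G)$;
\item there are real projections $p_n\in M$ with $\tau(p_n)\to0$ and
$\liminf\|p_ng^n\|^2\ge\frac12\|g\|^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T=T_n$ run through a F{\o}lner sequence, so that $\beta_T\to1$ pointwise. We omit the
index $n$ where possible.

\smallskip
\emph{A random finite pattern.} Apply Lemma~\ref{separation} with $\Omega=X$, $\delta=1/n$,
\[
\cS_1=\operatorname{span}\{tf_i:t\in T,\ 0\le i\le r\},\qquad
\cS_2=\operatorname{span}\{tg:t\in T\}.
\]
As $V$ has odd order, we can write $E_2=E^+\sqcup E^-$ with $E^-=-E^+$. Let
$\epsilon=1/|V|$. For $|a|=1$ the formula
\[
\nu_a(v)=\frac1{|V|}\Big(1+2\epsilon\operatorname{Re}\sum_{\zeta\in E^+}a\,\overline{\zeta(v)}\Big)
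\]
defines a probability on $V$. Under it $\zeta(v)$ has mean $0$, $\epsilon a$ or
$\epsilon\bar a$, according as $\zeta$ lies in $E_1$, $E^+$ or $E^-$.

Apply Lemma~\ref{product} with $\theta=\epsilon^2$ and $\eta=L^{-3/2}$, where $L=n|T|$. Put
$C=S_K\cdots S_1T$. Choose independently a point $\omega\in\Omega'$ and elements
$v_{k,s}\in V$ with laws $\nu_{\alpha_k(s)}$, for $k\le K$ and $s\in S_k$. To a family
$\phi=(\phi_t)_{t\in T}$ in $L^2(\Omega')$ we attach the random function
\[
W\phi(s_K\cdots s_1t)=\phi_t\big((v_{K,s_K}+\dots+v_{1,s_1})\omega\big)
\]
on $C$, extended by zero to $G$. Put $\|\phi\|_T^2=|T|^{-1}\sum_t\|\phi_t\|^2$ and
\[
R_{\phi,\psi}(s)=\frac1{|C|}\,\E\sum_{c\in G}\overline{W\phi(c)}\,W\psi(cs).
\]
This is a coefficient of a multiple of the right regular representation, whence
\begin{equation}\label{bound}
\|R_{\phi,\psi}\|_{A(G)}\le\|\phi\|_T\|\psi\|_T .
\end{equation}
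For $\zeta\in E^+$ the mean of $\overline{\zeta(v_{k,s})}\zeta(v_{k,s'})$ is $1$ if $s=s'$
and $\theta\,\overline{\alpha_k(s)}\alpha_k(s')$ otherwise. Divided by $|S_k|$, this is the
coefficient of $s^{-1}as'$ in $\Psi_k(a)$. Therefore, if all $\phi_t,\psi_t$ are annihilated
by $P_0$,
\begin{equation}\label{density}
\sum_sR_{\phi,\psi}(s)\,s=\frac1{|T|}\sum_{\zeta\ne0}\ \sum_{t,t'\in T}
\langle P_\zeta\phi_t,P_\zeta\psi_{t'}\rangle\;t^{-1}m_\zeta\,t',
\end{equation}
where $m_\zeta$ is $1$, $m$ or $\bar m$ according as $\zeta$ lies in $E_1$, $E^+$ or $E^-$.

For a function $h$ on $X$ write $\tilde h=(th)_{t\in T}$. Let $R^0$ be the form $R$ for
$K=0$. It also satisfies \eqref{bound}, and
$R^0_{\tilde f_i,\tilde f_j}=\beta_T\gamma_{f_i,f_j}$. By \eqref{density}, $R$ and $R^0$
agree on families with values in the range of $P_{E_1}$. Since
$\|\tilde f_i-P_{E_1}\tilde f_i\|_T\le\|f_i\|/n$, we conclude from \eqref{unit} that
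\begin{equation}\label{flat}
R_{\tilde f_i,\tilde f_j}\longrightarrow\gamma_{f_i,f_j}\quad\text{in }A(G).
\end{equation}

Let $q$ be the spectral projection of $m$ for $(L,\infty)$. Then $\tau(q)\le1/L$ and
$\tau(m(1-q))\le L^{1/2}\tau(m^{1/2})\le1/L$. The projection
\[
p=p_n=\bigvee_{t\in T}t^{-1}(q\vee\bar q)\,t
\]
is real, and $\tau(p)\le2/n$. For $\zeta\in E_2$ and $t\in T$ we have
$\|m_\zeta^{1/2}t(1-p)\|_2^2\le1/L$, so $|\tau(t^{-1}m_\zeta t'(1-p))|\le1/L$ for
$t,t'\in T$. Take $\psi=P_{E_2}\tilde g$. As $1-p$ is real and self-adjoint,
$R_{\psi,\psi}(1-p)$ is the trace of the product of $1-p$ with the element \eqref{density}.
It is thus at most $|T|\,\|g\|^2/L=\|g\|^2/n$. Together with \eqref{bound} and
$R_{\tilde g,\tilde g}(e)=\|g\|^2$, this gives
\begin{equation}\label{sing}
R_{\tilde g,\tilde g}(p_n)\longrightarrow\|g\|^2 .
\end{equation}

\smallskip
\emph{A stationary process.} We use Matheron's dead leaves construction \cite{Ma}. Give each
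$u\in G$ a uniform label in $[0,1]$ and a copy $W_u$ of the random pattern
$W\tilde F:C\to\R^{r+2}$, all independent. This is the Bernoulli shift $X_n$. Among the $u$
with $s\in uC$, call the one with the least label the \emph{winner} at $s$, and set
$Y(s)=W_u(u^{-1}s)$ for this $u$. Let $F^n=Y(e)$, so that $sF^n=Y(s)$.

Each $W_u(c)$, $c\in C$, has the law of $F$, and hence so does $F^n$. There are
$|C|(2-\beta_C(s))$ elements $u$ for which $uC$ meets $\{e,s\}$. A given $u$ with
$e,s\in uC$ wins at both sites exactly when it has the least label among them. If the two
winners differ, the two values are independent and of mean zero, given the labels. So for
any components $h,h'$ of $F$,
\begin{equation}\label{leaves}
\gamma_{h^n,h'^n}=\frac{R_{\tilde h,\tilde h'}}{2-\beta_C}
=\sum_{j\ge0}2^{-j-1}\beta_C^{\,j}\,R_{\tilde h,\tilde h'} .
\end{equation}
As $C$ is a disjoint union of left translates of $T$, we have $\beta_C\ge\beta_T\to1$. Now
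(b) follows from \eqref{flat} and \eqref{unit}. For $h=h'=g$ every term of \eqref{leaves} is
positive definite, and the first is $\frac12R_{\tilde g,\tilde g}$. So (c) follows from
\eqref{sing}.

Finally let $u$ be the winner at $e$. Then $u^{-1}=s_K\cdots s_1t$ is uniform in $C$, and
$u$ also wins at $s$ with probability $\beta_C(s)/(2-\beta_C(s))$. Hence, with probability
tending to one, $tB\subset T$ and $u$ wins on all of $B$. Given labels with this property,
$(Y(s))_{s\in B}$ has the law of $(tsF)_{s\in B}$, which is that of $(sF)_{s\in B}$. This
proves (a).
\end{proof}

\section{Lebesgue spectrum of the generic process}\label{main}

Let $\pi$ act on the real Hilbert space $H$ and satisfy the hypotheses of Theorem~\ref{A}.
By an \emph{embedding} we mean a linear isometry commuting with $G$.

\begin{lemma}\label{absorb}
In Proposition~\ref{prop}, suppose that $g\ne0$ and that
$\gamma_{f_i,f_j}=\gamma_{\xi_i,\xi_j}$ for some $\xi_0,\dots,\xi_r\in H$. After multiplying
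$X_n$ by another Bernoulli shift, there are embeddings $J_n:H\to L^2_0(X_n)$ such that
$\|J_n\xi_i-f_i^n\|\to0$ and, for large $n$, the projection of $g^n$ on $J_nH$ has squared
norm at least $\|g\|^2/(5k)$.
\end{lemma}

\begin{proof}
The positive normal functional $(a_{ij})\mapsto\sum\langle\xi_i,a_{ij}\xi_j\rangle$ on the
matrices of order $r+1$ over $M$ has a real density with respect to the trace. The rows
$b_i\in\ell^2(G)^{r+1}$ of the square root of this density are real, and
$\gamma_{b_i,b_j}=\gamma_{\xi_i,\xi_j}$. Define $b_i^n$ from the $f_i^n$ in the same way. By
(b) and \eqref{PS}, $b_i^n\to b_i$.

Embed $H$ in the real space $\ell^2(G)^{r+1}\oplus\ell^2(G)^{\oplus\infty}$ so that
$\xi_i\mapsto b_i$. Embed the latter space in $L^2_0(X_n\times[0,1]^G)$ so that
$b_i^n\mapsto f_i^n$, by sending the orthogonal complement of the orbits of the $b^n_i$ into
$L^2_0([0,1]^G)$. The composition is an embedding $I_n$ with $\|I_n\xi_i-f_i^n\|\to0$.

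Let $P$ be the projection on $I_nH$. If $\|Pg^n\|^2\ge\|g\|^2/4$, take $J_n=I_n$. Otherwise
put $h=(1-P)p_ng^n$. Projections on invariant subspaces commute with $p_n$. So $p_nh=h$ and,
by (c), $\|h\|^2\ge\|g\|^2/5$ for large $n$. The cyclic space of $h$ is orthogonal to
$I_nH$. It embeds in $\ell^2(G)$, by the argument of the first paragraph, and hence in
$H^{\oplus k}$. One coordinate $A$ of this last embedding satisfies
$\|Ah\|^2\ge\|h\|^2/k$. Let $K$ be the orthogonal complement of $\ker A$ in the cyclic
space, and let $h'$ be the projection of $h$ on $K$. Then $\|h'\|^2\ge\|g\|^2/(5k)$. The
polar decomposition of $A$ gives an embedding $U$ of $K$ onto an invariant subspace
$H_n\subset H$. Define
\[
J_n=U^{-1}\ \text{on }H_n,\qquad J_n=I_n\ \text{on }H\ominus H_n .
\]
This is an embedding whose range contains $K$. The projection of $g^n$ on $K$ has norm at
least $\|h'\|$, because $p_n$ maps it to $h'$.

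It remains to see that the projections $Q_n$ on $H_n$ tend to zero strongly. The space $H_n$
is generated by the vector $Uh'$, which is fixed by $p_n$. So its von Neumann dimension is
at most $\tau(p_n)$. Regard $H$ as a subspace of $\ell^2(G)^{\oplus\infty}$ and let $e_j$ be
the vector $\delta_e$ of the $j$-th copy. The dimension of $H_n$ is $\sum_j\|Q_ne_j\|^2$.
Thus $Q_nse_j\to0$ for all $s$ and $j$, and these vectors $se_j$ are total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We use Baire's theorem through points of continuity, as is done in convex integration
\cite{DS}. Let $\xi_1,\xi_2,\dots$ be dense in $H$. Let $G$ act by the shift on
$X=\R^{\mathbb N\times G}$, and denote the coordinate functions by $sx_i$. Consider the
invariant probabilities $\mu$ under which the coordinates have mean zero and
\[
\Big\|\sum a_{i,s}\,sx_i\Big\|_{L^2(\mu)}\le\Big\|\sum a_{i,s}\,s\xi_i\Big\|
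\]
for all finite sums with rational coefficients. They form a compact metrizable set in the
weak topology. The left side is lower semicontinuous in $\mu$, so the set $\mathcal P$ where
equality always holds is a $G_\delta$, and hence a Polish space. It is not empty, since it
contains a Gaussian measure. For $\mu\in\mathcal P$ there is an embedding
$J_\mu:H\to L^2_0(\mu)$ with $J_\mu\xi_i=x_i$.

Take a countable family of bounded Lipschitz functions $\phi$, each depending on finitely
many coordinates, which is dense in every $L^2(\mu)$. Let $d_\phi(\mu)$ be the squared
distance from $\phi$ to $\R\oplus J_\mu H$. It is an infimum of continuous functions on
$\mathcal P$, so it is upper semicontinuous. The common points of continuity of all the
$d_\phi$ therefore form a residual set. Let $\mu$ be one of them. We claim that
$d_\phi(\mu)=0$ for all $\phi$.

Write $\phi=a+J_\mu\xi_0+g$ with $a\in\R$, $\xi_0\in H$ and $g\perp\R\oplus J_\mu H$, and
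suppose that $g\ne0$. Fix a neighbourhood of $\mu$ defined by finitely many coordinates.
Choose $r$ so that these coordinates, and those on which $\phi$ depends, have indices
$i\le r$. Apply Proposition~\ref{prop} and Lemma~\ref{absorb} to $f_i=J_\mu\xi_i$,
$0\le i\le r$, and $g$. Let $\mu_n\in\mathcal P$ be the law of $(sJ_n\xi_i)_{i\ge1,s\in G}$.
By (a), $\mu_n$ lies in the given neighbourhood for large $n$.

By (a) again, the function $\phi((sf_i^n)_{i,s})-a-f^n_0-g^n$ vanishes with probability
tending to one, and its square is uniformly integrable. Since $\phi$ is Lipschitz, it
follows that
\[
\big\|\phi\big((sJ_n\xi_i)_{i,s}\big)-a-J_n\xi_0-g^n\big\|\to0 .
\]
Hence $\limsup d_\phi(\mu_n)\le(1-\frac1{5k})\|g\|^2=(1-\frac1{5k})d_\phi(\mu)$. The
neighbourhood was arbitrary, so this contradicts continuity at $\mu$.

Thus $J_\mu H=L^2_0(\mu)$. The action is mixing because the coefficients of $\lambda$ vanish
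at infinity, and it is faithful because $\pi^{\oplus k}$ contains $\lambda$. By a theorem of
Tucker-Drob \cite{TD}, every faithful mixing action of a countably infinite group is free.
\end{proof}

\begin{proof}[Proof of the Corollary]
Here $M$ is a factor of type $\mathrm{II}_1$. If $\pi\ne0$, some finite multiple of its
complexification contains the complex regular representation. Forgetting the complex
structure, we see that Theorem~\ref{A} applies. There is no minimal non-zero real projection
$p\in M$: the real elements of $pMp$ would form a normed division algebra, and $pMp$ would
be finite dimensional. So real projections of every trace in $[0,1]$ exist, and every
dimension occurs.
\end{proof}

\section{A generating function with values $\pm1$}\label{signs}

Now $G=\Z$, $\T=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$. A stationary sequence $(y_n)$ has
spectral density $D$ if $\E\,\bar y_0y_n=\int e(n\theta)D(\theta)\,d\theta$. The correction
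in Lemma~\ref{absorb} destroys boundedness, so we need pointwise upper bounds for spectral
densities. Sampling a function on a torus whose frequencies are not parallel, and then
rounding values in $[-1,1]$ to signs, are ideas used in \cite{O2}. We carry out both steps
by other means.

\begin{lemma}\label{halves}
Let $V=(\Z/3\Z)^l$, let $E_+,E_-$ be symmetric sets partitioning
$\widehat V\setminus\{0\}$, and let $\epsilon>0$. There are an even Borel function
$a:\T\to\{-1,1\}$ and a stationary sequence $(v_j)$ in $V$ such that, for $\zeta\in E_\pm$,
the sequence $\zeta(v_j)$ has a spectral density $D_\zeta\le1\pm a+\epsilon$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. Define $\Theta:\T^{l\times L}\to V$ by
$\Theta(\beta)_i=\sum_{h\le L}\lfloor3\beta_{ih}\rfloor \bmod 3$, and expand
$\zeta\circ\Theta=\sum_kc_\zeta(k)e(k\cdot\beta)$. Adding $\frac13$ to $\beta_{ih}$ shows
that $c_\zeta(k)=0$ unless $k_{ih}\equiv\zeta_i\pmod3$ for all $i,h$. So the frequencies of
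different characters are disjoint. Put $\sigma(k)=\pm1$ when $c_\zeta(k)\ne0$ for some
$\zeta\in E_\pm$; then $k\neq0$ and $\sigma(-k)=\sigma(k)$.

Under the probability $|c_\zeta|^2$ the coordinates of $k$ are independent. If
$\zeta_i\ne0$, each $k_{ih}$ has modulus one with a fixed positive probability. So for large
$L$ there is a finite set $\cM$ of primitive frequencies, no two of them parallel, such that
$\pm\cM$ has mass at least $1-\eta$ for each $\zeta\ne0$. Choose a finite set
$\cM'\supset\pm\cM$ of non-zero vectors with mass at least $1-2^{-|\cM|}\eta$ for each
$\zeta\neq0$.

Let $a$ be even and equal to independent random signs on $R$ equal subintervals of
$[0,\frac12]$. For $\alpha\in\T^{l\times L}$ put
\[
\rho(\alpha)=\prod_{k\in\cM}\big(1+\sigma(k)a(k\cdot\alpha)\big).
\]
For $k_0\ne0$ let $\rho_{k_0}$ be the density of the image of $\rho\,d\alpha$ under
$\alpha\mapsto k_0\cdot\alpha$. It is at most $2^{|\cM|}$. Expand the product and consider a
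term $\prod_{k\in\mathcal N}a(k\cdot\alpha)$ in which some $k_1\in\mathcal N$ is not
parallel to $k_0$. The squared $L^2$ norm of its contribution to $\rho_{k_0}$ is the
integral of
\[
\prod_{k\in\mathcal N}a(k\cdot\alpha)\,a(k\cdot\alpha')
\]
with respect to Haar measure on the group $\{k_0\cdot\alpha=k_0\cdot\alpha'\}$. Almost
everywhere on this group, $k_1\cdot\alpha$ differs from all the other arguments of $a$ and
from their negatives. At such a point the expectation over the signs vanishes for large $R$.
So these terms tend to zero in mean square as $R\to\infty$. At most one vector of $\cM$ is
parallel to $k_0$. Therefore
\[
\rho_{k_0}=1+\sigma(k_0)a+o(1)\quad(k_0\in\pm\cM),\qquad
\rho_{k_0}\le2+o(1)\quad(k_0\in\cM'),
\]
with errors in mean square over $\T$ and the signs. The same argument with $\alpha,\alpha'$
independent gives $\int\rho=1+o(1)$.

We can thus fix $R$ and the signs so that $\int\rho$ is as close to $1$ as we wish, and the
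errors are at most $\eta$ outside a set $\mathcal E\subset\T$ of arbitrarily small measure.
Replace $\rho(\alpha)$ by zero whenever $k_0\cdot\alpha\in\mathcal E$ for some
$k_0\in\cM'$. The mass lost is at most $2^{|\cM|}|\cM'|\,|\mathcal E|$, so we may assume
that a factor at most $1+\eta$ turns what remains into a probability. Let $\alpha$ have this
law, let $\beta$ be uniform and independent of $\alpha$, and put $v_j=\Theta(\beta+j\alpha)$.
The spectral measure of $\zeta(v_j)$ is the sum of the laws of $k\cdot\alpha$ with weights
$|c_\zeta(k)|^2$. Splitting the sum into $\pm\cM$, the rest of $\cM'$, and the remaining
$k$, we obtain
\[
D_\zeta\le(1+\eta)\big((1\pm a+\eta)+\eta(2+\eta)+\eta\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{round}
For each $\eta>0$ there is $\epsilon>0$ with the following property. Let $(y_n)$ be
stationary with values in $[-1,1]$, with $\E y_0=0$, $\E y_0^2\ge1-\epsilon$ and spectral
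density at most $1+\epsilon$. Then there is a sequence $(x_n)$ of uncorrelated signs of mean
zero, jointly stationary with $(y_n)$, such that $\|x_0-y_0\|\le\eta$.
\end{lemma}

\begin{proof}
Fix a small $\beta>0$. The sequence $y'=y/\sqrt{1+\epsilon}$ has a density $D\le1$. Put
$\rho=(1-\beta)^2\beta^{-2}(1-D)$, so that $0\le\rho\le\beta^{-2}$ and
$\int\rho\le2\epsilon\beta^{-2}$. Define $r(0)=1$ and $r(n)=\sin(\frac\pi2\hat\rho(n))$ for
$n\ne0$. Then
\[
\sum_{n\ne0}\big|r(n)-\tfrac\pi2\hat\rho(n)\big|\le\sum_n|\hat\rho(n)|^3
\le\|\rho\|_1^2\|\rho\|_\infty\le r(0)-\tfrac\pi2\hat\rho(0)
\]
if $\epsilon$ is small in terms of $\beta$. So $r-\frac\pi2\hat\rho$ is positive definite,
and hence so is $r$. Let $\sigma_n$ be the signs of a Gaussian sequence with covariance $r$,
independent of $y$. For $n\ne0$ we have
$\E\sigma_0\sigma_n=\frac2\pi\arcsin r(n)=\hat\rho(n)$. The variables
$z_n=(1-\beta)y'_n+\beta\sigma_n$ therefore lie in $[-1,1]$ and are uncorrelated. Given $y$
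and $\sigma$, let the $x_n$ be independent signs with means $z_n$. They are uncorrelated,
and $\E x_0y_0=(1-\beta)\E y_0'y_0$ is as close to $1$ as we wish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\mathcal W$ be the compact set of shift invariant probabilities on $\{-1,1\}^\Z$ for
which $1$ and the coordinates $x_n$ are orthonormal. For signs of mean zero, orthogonality
is the same as pairwise independence. Let $\phi$ be the indicator of a cylinder and let
$\eta>0$. The set of $\mu\in\mathcal W$ for which $\phi$ is at distance less than $\eta$
from the span of $1$ and the $x_n$ is open. By Baire's theorem it suffices to show that it
is dense.

Let $\mu\in\mathcal W$. Apply the dead leaves construction to the pattern $(x_n)_{n\in C}$,
where $C$ is a long interval. By \eqref{leaves} this gives a finitely dependent element of
$\mathcal W$, and it is close to $\mu$. So we may assume that $\mu$ is finitely dependent.
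Let $U$ be the shift operator and $f=x_0$. Then $\phi=c+\sum a_nU^nf+g$, where the sum is
finite and $g$ is orthogonal to $1$ and to all $U^nf$. We may assume $g\ne0$. The spectral
density of $g$ is an even trigonometric polynomial. By the Fej\'er--Riesz theorem it equals
$|b|^2$, where $b$ has real coefficients $b_n$. The function $h=b(U)^{-1}g$, in the cyclic
space of $g$, is real and has an orthonormal orbit, and
\begin{equation}\label{rel}
\phi=c+\sum a_nU^nf+\sum b_nU^nh .
\end{equation}

We choose $N$ large, then $\epsilon$ small, then $\delta$ small. Put $f_t=U^tf$, $h_t=U^th$
and $u^\pm_t=f_t\pm h_t$ for $0\le t<N$. The $u_t^+$ and the $u_t^-$ span orthogonal spaces.
Lemma~\ref{separation} gives a model and sets $E_\pm$ for these spaces and $\delta$. Take
$a$ and $(v_j)$ from Lemma~\ref{halves}. Choose $\omega\in\Omega'$ and a uniform
$o\in\{0,\dots,N-1\}$, independent of each other and of $(v_j)$. For a family
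$\psi=(\psi_t)$ in $L^2(\Omega')$ put
\[
W\psi(jN+t-o)=\psi_t(v_j\omega)\qquad(j\in\Z,\ 0\le t<N).
\]
These sequences are jointly stationary, and $\|W\psi(0)\|^2=N^{-1}\sum_t\|\psi_t\|^2$. If
all $P_0\psi_t$ vanish, $W\psi$ has the spectral density
\begin{equation}\label{block}
\sum_{\zeta\ne0}D_\zeta(N\theta)\,\|P_\zeta\hat\psi(\theta)\|^2,\qquad
\hat\psi(\theta)=N^{-1/2}\sum_te(-t\theta)\psi_t .
\end{equation}

We have $\|P_0f_t\|\le\sqrt2\,\delta$. Let $A$ be the invariant set where all
$|P_0f_t|\le\sqrt\delta$, and put
\[
f'_t=(1+\sqrt\delta)^{-1}1_A\,(f_t-P_0f_t).
\]
Then $|f'_t|\le1$, $P_0f'_t=0$, and $\|f'_t-f_t\|\to0$ as $\delta\to0$. Since
$\hat f=\frac12(\hat u^++\hat u^-)$ and $\|\hat u^\pm(\theta)\|^2=2$, for small $\delta$ we
have $\|P_{E_\pm}\widehat{f'}(\theta)\|^2\le\frac12+\epsilon$ for all $\theta$. By
\eqref{block} the density of $Wf'$ is at most
\[
\big((1+a+\epsilon)+(1-a+\epsilon)\big)\big(\tfrac12+\epsilon\big)=1+O(\epsilon).
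\]
Lemma~\ref{round} gives a sequence $(x'_n)$ with law $\mu'\in\mathcal W$, jointly stationary
with the $W\psi$, such that $\|x'_0-Wf(0)\|$ is as small as we wish.

Let $\Lambda$ be the unitary operator obtained by applying the function
$\theta\mapsto a(N\theta)$ to the shift of this joint system. If $\psi$ has values in the
range of $P_{E_\pm}$, then \eqref{block} and Lemma~\ref{halves} give
$\|\Lambda W\psi(0)\mp W\psi(0)\|^2\le4\epsilon\|W\psi(0)\|^2$. Taking
$\psi=P_{E_\pm}u^\pm$ and adding, we find
\[
\|\Lambda Wf(0)-Wh(0)\|=O(\sqrt\epsilon+\delta).
\]
So $Wh(0)$ is close to $\Lambda x'_0$, which lies in the closed span of the $x'_n$.

A fixed finite window lies in a single block, except for a set of values of $o$ of
probability $O(1/N)$. When it does, $(Wf,Wh)$ has on this window the law of
$(U^nf,U^nh)_n$. Hence $\mu'$ is close to $\mu$, and \eqref{rel} holds for $(Wf,Wh)$ up to
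$O(N^{-1/2})$ in $L^2$. It follows that $\phi(x')$ is as close as we wish to the span of $1$
and the $x'_n$.
\end{proof}

\noindent{\bf Remarks}
\begin{enumerate}[1)]
\item Banach's question is recorded by Ulam \cite[p.~76]{Ul} for the real line. The version
for probability spaces, with simple or finite multiplicity, is Rokhlin's \cite{Ro}. Group
actions entered the subject with Kirillov \cite{Ki}. For special groups there are algebraic
examples: the multiplicative group of a countably infinite field permutes the non-trivial
characters of the dual of the additive group simply transitively. To our knowledge
Theorem~\ref{A} is new already for $\Z^2$. A product of two copies of the example in
\cite{O1} is not a mixing action of $\Z^2$.

\item A Lebesgue component of multiplicity two was found by Mathew and Nadkarni \cite{MN}.
Simple Lebesgue spectrum for flows is treated by Prikhod'ko \cite{Pr}, and an infinite
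measure preserving example is presented by el Abdalaoui \cite{Ab}.

\item Theorem~\ref{A} extends the result of \cite{AN} to every countable group $\Gamma$ with
an infinite amenable subgroup $G$. Induce to $\Gamma$ an action of $G$ with simple Lebesgue
spectrum. The induced action is free and ergodic, preserves a non-atomic $\sigma$-finite
measure, and has the unitary representation $\ell^2(\Gamma/G)\oplus\ell^2(\Gamma)$. The two
summands are disjoint, since every non-zero subrepresentation of the first has a non-zero
$G$-fixed vector.

\item Amenability was used twice, in Lemma~\ref{factor} and in the choice of $T$. We do not
know whether every countably infinite group has a probability preserving action with simple
Lebesgue spectrum, nor whether Theorem~\ref{B} holds for all amenable groups.
\end{enumerate}

\end{document}
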